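# More than half of Dirichlet L-functions do not vanish at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that, for every large prime $q$, more than $50.007\%$ of the primitive characters $\chi$ modulo $q$ satisfy $L(1/2,\chi)\neq0$. The previous unconditional record for the mollifier method was $5/13$, and the best proportion known to follow from the generalised Riemann hypothesis (GRH) was $1/2$. We also show that GRH implies a proportion $1/2+c$, with $c>0$, for every large modulus. The main new tool for the unconditional results is a power saving for bilinear forms in the Kloosterman sums $S(n,\bar m;q)$ with both variables as long as $q^{1-\varepsilon}$.

## 1. Introduction

Throughout, $q\not\equiv2\pmod 4$. Let $\kappa(q)$ be the proportion of primitive characters modulo $q$ with $L(1/2,\chi)\ne0$. Let $\kappa_+(q)$ and $\kappa_-(q)$ be the proportions among the even and the odd ones. Chowla's conjecture predicts $\kappa(q)=1$.

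Balasubramanian and Murty [BM] obtained the first positive proportion. The later lower bounds, up to $o(1)$, are as follows.

| Moduli | Proportion | Source |
|---|---|---|
| all | $1/3$, $0.3411$, $7/19$ | Iwaniec–Sarnak [IS], Bui [Bu], Qin–Wu [QW] |
| prime | $3/8$, $5/13$ | Khan–Ngo [KN], Khan–Milićević–Ngo [KMN] |
| all; squarefree; certain factorable | $3/8$; $5/13$; $2/5$ | Durkan–Pearce-Crump [DP] |
| all, under GRH | $1/2$ | Murty [Mu]; see also [HR] |

The value $1/2$ has been a barrier. Drappeau, Pratt and Radziwiłł [DPR] passed it by both assuming GRH and averaging over $q$. An unconditional averaged result of Pratt beyond $1/2$ contained an error; see [CM].

A preprint of December 2026 [RH] presents a proof of GRH for Dirichlet $L$-functions. We have not checked it and do not use it. If it is granted, the record for individual moduli is $1/2$. Our first two theorems go past that value.

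**Theorem 1.** *Unconditionally, as $q\to\infty$ through the primes,*
$$\kappa_+(q)\ge\frac{9601}{19196}-o(1)=0.50015\ldots-o(1),\qquad \kappa_-(q)\ge\frac12-o(1).$$
*In particular, $\kappa(q)>0.50007$ for every sufficiently large prime $q$.*

**Theorem 2.** *Assume GRH for Dirichlet $L$-functions. There is an absolute constant $c>0$ such that $\kappa_\pm(q)\ge\frac12+c$ for every sufficiently large $q$.*

Granting [RH], Theorem 2 is unconditional. Without GRH, we reach $1/2$ for almost all composite moduli. Let $q_3$ be the product of the prime powers $p^\nu\,\|\,q$ with $\nu\ge3$.

**Theorem 3.** *Write $q_3=q^\eta$. Unconditionally,*
$$\kappa_\pm(q)\ge\frac{1-\eta}{2-\eta}-o(1).$$
*In particular, $\kappa(q)\ge\frac12-o(1)$ for all cube-free $q$, and for a set of moduli of density one.*

Theorems 1 and 3 rest on the following estimate, in which $G(\chi)$ is the Gauss sum and the star restricts to primitive characters.

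**Theorem 4.** *For each $0<\varepsilon\le1$ there is $\delta>0$ with the following property. For all $q$ and all complex sequences $(a_n)$, $(b_m)$ supported on $0<|n|,|m|\le q^{1-\varepsilon}/q_3$,*
$$\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}\frac{G(\chi)^2}{q}\sum_n a_n\bar\chi(n)\sum_m b_m\chi(m)\ll_\varepsilon q^{-\delta}\|a\|_2\|b\|_2 .$$

For prime $q$ this says that $\sum a_nb_mS(n,\bar m;q)\ll q^{1-\delta}\|a\|_2\|b\|_2$. Orthogonality of characters gives the case $\delta=0$.

**Method.** To prove Theorem 4 we show that a high Schatten norm of the matrix is nearly bounded. We then use dilations to turn one large singular value into many. The traces that arise are exponential sums in many variables. We bound their moments by a new uncertainty principle over finite fields (§3).

Several ingredients have precedents:

- Playing traces against multiplicities goes back to Sarnak and Xue [SX].
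- Our dilations are a form of the amplifier of Duke, Friedlander and Iwaniec [DFI].
- Trace methods for Kloosterman matrices appear in work of Pascadi and of Blomer and Pascadi [BP].
- Deducing a stratification from moments is an idea of Xu [Xu], developed in [FKMS].

The obstruction at $1/2$ is the possibility that all low-lying zeros sit on the lattice $\frac12+\frac{i\pi}{\log q}\mathbb Z$. We exclude it by computing the first moment of $L(1/2,\chi)$ against Dirichlet polynomials slightly longer than $q$. This is done directly under GRH in §8, which depends only on §2. It is done through a mollifier, with no reference to zeros, in §7.

## 2. Preliminaries

Fix a parity, and let $\mathbb E$ be the average over the primitive characters modulo $q$ of that parity. There are $q^{1-o(1)}$ of them, and the two parity classes differ in size by $O(1)$. Write $\mathcal L=\log q$ and $L=L(1/2,\chi)$. The root number $W(\chi)$ is $G(\chi)/\sqrt q$ or $G(\chi)/(i\sqrt q)$ according to the parity.

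A *polynomial of length $X$* is a sum $A=\sum_{n\le X}a_n\chi(n)n^{-1/2}$ with $|a_n|\le q^{o(1)}$.

**Orthogonality.** If the product of the lengths of $A$ and $B$ is at most $q^{2-\varepsilon}$, then
$$\mathbb E\,A\bar B=\sum_{(n,q)=1}\frac{a_n\bar b_n}{n}+O(q^{-\varepsilon/2+o(1)}).\tag{2.1}$$
Indeed, for $m\neq n$ we have $|\mathbb E\chi(m)\bar\chi(n)|\le q^{-1+o(1)}\big((m-n,q)+(m+n,q)\big)$. These greatest common divisors have average $q^{o(1)}$ on each dyadic box.

**Approximate functional equation** [IK, §5.2]. For $r\in\{1,2\}$ and $XY=q^r$,
$$L^r=\sum_n\frac{d_r(n)\chi(n)}{\sqrt n}V_r\Big(\frac nX\Big)+W(\chi)^r\sum_n\frac{d_r(n)\bar\chi(n)}{\sqrt n}V_r\Big(\frac nY\Big).\tag{2.2}$$
Here $V_r(x)=1+O(x^{1/6})$, and $V_r$ decays rapidly. Up to negligible errors, the two sums have lengths $Xq^{o(1)}$ and $Yq^{o(1)}$. Taking $r=1$ and $Y=q^{-\varepsilon/2}$ gives
$$\mathbb E\,LB=b_1+o(1)\quad\text{for $B$ of length }q^{1-\varepsilon}.\tag{2.3}$$

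**Gauss sums** ([MV]; [DP, Lemma 4.1]). For $(x,q)=1$,
$$\sideset{}{^*}\sum_{\chi\bmod q}G(\chi)\chi(x)=\sum_{\substack{q_1q_2=q\\(q_1,q_2)=1}}\mu^2(q_1)\varphi(q_2)\,e\Big(\frac{\overline{xq_1}}{q_2}\Big).\tag{2.4}$$

**The mollified second moment** ([IS]; see [DP, Lemma 4.3] for both parities). For fixed $0<\theta<1/2$,
$$\mathbb E|LM_\theta|^2=1+\frac1\theta+o(1),\qquad M_\theta=\sum_{m\le q^\theta}\frac{\mu(m)\chi(m)}{\sqrt m}\Big(1-\frac{\log m}{\theta\mathcal L}\Big).\tag{2.5}$$

Finally, if $F=LM$ for any $M=M(\chi)$, then Cauchy's inequality applied to $\Re F$ gives
$$\kappa_\pm(q)\ge\frac{2(\Re\,\mathbb EF)^2}{\mathbb E|F|^2+\Re\,\mathbb EF^2}.\tag{2.6}$$
This is the two-piece mollifier of Michel and VanderKam [MV] in another form. The difficult term is $\mathbb EF^2$.

## 3. An uncertainty principle

Fix a prime $p$. In this section constants may depend on $p$; uniformity is recovered in Lemma 4.2. Let $\mathbb F$ range over the finite extensions of $\mathbb F_p$, and put $\psi(x)=e(\operatorname{Tr}x/p)$.

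Let $V$ be a $d$-dimensional affine space over $\mathbb F_p$ with a nondegenerate symmetric bilinear form $x\cdot\xi$. The form defines gradients, and it defines the unitary Fourier transform $\mathcal F$ on $\ell^2(V(\mathbb F))$. We write $\|T\|_{2k}=(\operatorname{tr}(T^*T)^k)^{1/2k}$ for the Schatten norm.

A *cone* is a subset stable under nonzero scalars. Let $C$ be a nonempty closed cone. Call an irreducible closed subset $Z\subset V_{\overline{\mathbb F}_p}$ *$C$-characteristic* if $\nabla f(z)\in C$ for every $z\in Z$ and every polynomial $f$ vanishing on $Z$. The same then holds for rational $f$ that are regular at $z$.

**Proposition 3.1.** *Let $Y$ be a locally closed cone and $C$ a nonempty closed cone, both defined over $\mathbb F_p$. Suppose that no $C$-characteristic $Z\subset\overline Y$ meets $Y$. Then, for $k\ge3d$, the norm $\|1_C\mathcal F1_Y\|_{2k}$ is bounded independently of $\mathbb F$.*

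We use perverse $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\ne p$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. A perverse sheaf is *conic* if it is equivariant under scalars. We need three standard facts.

1. Conicity passes to Fourier transforms, and to the perverse constituents of restrictions to closed cones. Away from the origin, a conic perverse sheaf is pulled back from projective space. (Use base change and [BBD, §4.2].)
2. Deligne's Fourier transform $K\mapsto\widehat K$ on $\mathbb A^n$ is an equivalence on perverse sheaves. It preserves purity and raises weights by $n$ [KL].
3. If a complex has weights $\le w$, then so do its restrictions, and its $j$th perverse cohomology has weights $\le w+j$. Simple mixed perverse sheaves are pure [BBD, §§5.1, 5.3, 5.4].

The next lemma is an instance of the compatibility of singular support with the Radon transform, due to Brylinski [Br] and Beilinson [Be]. We give a direct proof modelled on [Be, §3].

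**Lemma 3.2.** *If $K$ is a conic perverse sheaf and $\widehat K$ is supported in $C$, then every irreducible component of the support of $K$ is $C$-characteristic.*

*Proof.* Work over $\overline{\mathbb F}_p$. Let $Z$ be a component, and let $f$ vanish on $Z$. Since $C$ is closed, it suffices to treat $z$ in a dense open subset of $Z$. So assume that $K_z\ne0$ and that $z$ lies on no other component.

Near $z$, the sheaf $K$ is supported in $f^{-1}(0)$. Its nearby cycles at $z$ therefore vanish, and its vanishing cycles satisfy $\Phi_f(K)_z\ne0$. Suppose that $\nabla f(z)\notin C$. We shall show that $\Phi_f(K)_z=0$.

Away from $0$, the sheaf $\widehat K$ is the pullback of a complex $\mathcal G$ on $\mathbb P=\mathbb P(V)$ supported on $\mathbb P(C)$. Pull $\mathcal G$ back to the tautological line bundle and push it forward to $V$. The result agrees with $\widehat K$ away from $0$. Integrating along the lines shows that its inverse Fourier transform is a shift of $Ra_*b^*\mathcal G$, where $a$ and $b$ are the two projections of
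$$I=\{(x,[\xi])\in V\times\mathbb P:\ x\cdot\xi=0\}.$$
Complexes supported at $0$ have constant transforms. Hence $K$ lies in the triangulated category generated by $Ra_*b^*\mathcal G$ and constant complexes.

Constant complexes have no vanishing cycles at $z$, because $\nabla f(z)\ne0$. As $a$ is proper, it remains to show that $\Phi_{f\circ a}(b^*\mathcal G)$ vanishes at each point $(z,[\xi])\in I$.

If $\xi\notin C$, then $b^*\mathcal G$ is zero near this point. If $\xi\in C$, then $\nabla f(z)$ is not a multiple of $\xi$, so $df(z)$ is nonzero on $\xi^\perp$. Thus $(b,f\circ a):I\to\mathbb P\times\mathbb A^1$ is smooth at the point. Vanishing cycles commute with smooth pullback, and they are zero for the constant family $\mathcal G$ on $\mathbb P\times\mathbb A^1\to\mathbb A^1$ [De1, 2.16]. This gives the contradiction. ∎

*Proof of Proposition 3.1.* Consider the simple conic perverse sheaves $K$ on $V\times V$, over $\mathbb F_p$, that are pure of weight at most $w$. Let $\mathcal T_w$ be the group generated by their trace functions $t_K$, taken for all $\mathbb F$ at once. Each member of $\mathcal T_w$ is $O(|\mathbb F|^{w/2})$ pointwise. The unitary Fourier transform of $V\times V$ and its inverse preserve $\mathcal T_w$.

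Let $i:S\to V\times V$ be a closed cone, and let $K$ be as above. If $K$ is supported in $S$, then $1_St_K=t_K$. Otherwise $K$ has no nonzero quotient supported in $S$, so $i^*K$ lies in perverse degrees $\le-1$. Fact 3 then gives
$$1_St_K\in\mathcal T_{w-1}.\tag{3.1}$$

Put $A=\mathcal F^{-1}1_C\mathcal F1_Y$. We claim that $A\otimes1$ maps $\mathcal T_w$ into $\mathcal T_{w-1}$. Note that $A\otimes 1$ is the operator of the same form on $V\times V$, built from $Y\times V$ and $C\times V$.

Write $1_Y=1_{\overline Y}-1_{\overline Y\setminus Y}$. By (3.1), we have $1_{Y\times V}t_K\in\mathcal T_{w-1}$ unless $K$ is supported in $\overline Y\times V$ and some component $Z$ of its support meets $Y\times V$. In that remaining case, $1_{Y\times V}t_K\equiv t_K$ modulo $\mathcal T_{w-1}$.

If $\widehat K$ were supported in $C\times V$, then $Z$ would be $(C\times V)$-characteristic by Lemma 3.2. Taking $f$ to depend only on the first factor, we would find that the closure of the first projection of $Z$ is $C$-characteristic. This contradicts the hypothesis. So (3.1) applies to $\widehat K$ and $C\times V$, and the claim follows.

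The indicator of the diagonal lies in $\mathcal T_d$. The kernel of $A^k$ therefore lies in $\mathcal T_{d-k}$, and
$$\|1_C\mathcal F1_Y\|_{2k}^{2k}=\operatorname{tr}A^k\ll|\mathbb F|^{d+(d-k)/2}\le1.\qquad∎$$

## 4. Traces of words in the Kloosterman matrix

Let $R$ be $\mathbb F$, $\mathbb F[t]/(t^2)$ or $\mathbb Z/p^2$. Its additive character $\psi_R$ is, respectively, $\psi$, the map $x_0+x_1t\mapsto\psi(x_1)$, or the map $x\mapsto e(x/p^2)$. On $\ell^2(R^\times)$ define
$$U(n,m)=\frac1{|R|}\sum_{z\in R^\times}\psi_R\Big(z+\frac n{mz}\Big),\qquad D_a=\operatorname{diag}\big(\psi_R(an)\big).$$

Let $Q(x',x'')=x'x''$ on $R^2$, and let $e_n$ be the $\ell^2$-normalised indicator of $\{Q=n\}$. Direct substitution gives
$$U(n,m)=\langle\mathcal Fe_{1/m},e_n\rangle,\tag{4.1}$$
where $\mathcal F$ is the unitary Fourier transform on $R^2$. Hence $\|U\|\le1$.

For $c=(a_1,b_1,\dots,a_k,b_k)\in R^{2k}$ put
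$$\tau_R(c)=\operatorname{tr}\prod_{i=1}^kD_{a_i}UD_{b_i}U^*.$$
The matrix $U$ is real and satisfies $U(-n,-m)=U(n,m)$, so $\tau_R(c)$ is real. Expanding the trace, with indices modulo $k$, gives
$$\tau_R(c)=\frac1{|R|^{2k}}\sum_{n,m,y,z\in(R^\times)^k}\psi_R(\Psi_c),\qquad \Psi_c=\sum_{i=1}^k\Big(a_in_i+b_im_i+y_i+\frac{n_i}{m_iy_i}+z_i+\frac{n_{i+1}}{m_iz_i}\Big).\tag{4.2}$$

**Lemma 4.1.** *Let $s\ge2$ be even, $p>s$ and $k\ge12s$. For $R=\mathbb F$ or $R=\mathbb F[t]/(t^2)$, the average of $|\tau_R(c)|^s$ over $R^{2k}$ is bounded independently of $\mathbb F$.*

*Proof.* Let $\Sigma\subset(R^\times)^s$ be given by $\sum n_i=0$. Let $\Sigma_0\subset\Sigma$ be given by $\sum n_i^j=0$ for all odd $j$ with $1\le j<s$, and put $\Sigma_1=\Sigma\setminus\Sigma_0$.

The average of $D_a^{\otimes s}$ over $a\in R$ is $1_\Sigma$. So the average in the lemma equals $\|1_\Sigma U^{\otimes s}1_\Sigma\|_{2k}^{2k}$. We bound the three terms of
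$$1_\Sigma U^{\otimes s}1_\Sigma=1_{\Sigma_0}U^{\otimes s}1_{\Sigma_0}+1_\Sigma U^{\otimes s}1_{\Sigma_1}+1_{\Sigma_1}U^{\otimes s}1_{\Sigma_0}.$$

*First term.* By Newton's identities, $n\in\Sigma_0$ if and only if $\prod(X-n_i)$ is an even polynomial. In particular, $\Sigma_0$ is stable under $(n_i)\mapsto(1/n_i)$.

We have $|\Sigma_0|\ll|R|^{s/2}$. This is clear for $R=\mathbb F$. For the other ring write $n_i=u_i+v_it$, and suppose the $u_i^2$ take exactly $r$ values. Then $r\le s/2$, and there are $O(|\mathbb F|^r)$ choices of $u$. The conditions $\sum u_i^{j-1}v_i=0$ have rank $r$ by Vandermonde, which leaves $|\mathbb F|^{s-r}$ choices of $v$.

Also $|U(n,m)|\le2|R|^{-1/2}$. For fields this is Weil's bound. For the other ring it follows by summing first over the coefficient of $t$ in $z$. Thus the first term has bounded Hilbert–Schmidt norm.

For the other two terms, regard $(R^2)^s$ as the $\mathbb F$-points of an affine space $V$ of dimension $d\le4s$. When $R=\mathbb F[t]/(t^2)$, the bilinear form is the coefficient of $t$ in the dot product. If $f$ is rational in the $R$-coordinates, its coefficient of $t$ has gradient equal to the formal gradient $\nabla f$. So in both cases we may apply the definition of "characteristic" to such $f$. Write $Q_i=Q(x_i)$, and note that $Q(\nabla Q(x))=Q(x)$.

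*Second term.* By (4.1), it is a compression of $1_C\mathcal F1_Y$, where
$$Y=\{x:(1/Q_i)_i\in\Sigma_1\},\qquad C=\Big\{\xi:\sum_i Q(\xi_i)=0\Big\}.$$
Suppose that a $C$-characteristic $Z\subset\overline Y$ meets $Y$. Put $f_j=\sum_iQ_i^{-j}$, so that $f_1$ vanishes on $Z$. If $f_j$ also vanishes on $Z$, then $\nabla(f_1+\lambda f_j)\in C$ on $Z\cap Y$ for every scalar $\lambda$. This says that
$$0=\sum_iQ_i\big(Q_i^{-2}+\lambda jQ_i^{-j-1}\big)^2=f_3+2\lambda jf_{j+2}+\lambda^2j^2f_{2j+1}.$$
For $j<s<p$ it follows that $f_{j+2}$ vanishes on $Z$. By induction, $f_j$ vanishes on $Z$ for all odd $j<s$. This contradicts $Z\cap Y\neq\emptyset$, so Proposition 3.1 applies.

*Third term.* Since $\Sigma_0$ is stable under inversion, the transpose of this term is a compression of $1_C\mathcal F1_Y$, where now
$$Y=\{x:(Q_i)_i\in\Sigma_1\},\qquad C=\Big\{\xi:\sum_i Q(\xi_i)^j=0\text{ for all odd }j<s\Big\}.$$
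The polynomial $\sum Q_i$ vanishes on $\overline Y$, and its gradient lies outside $C$ at every point of $Y$. Proposition 3.1 applies again. ∎

We next convert moment bounds into a bound that holds outside a small algebraic set, following Xu's idea. The *degree* of a closed set is the sum of the degrees of its geometric components.

**Lemma 4.2.** *Let $\pi:\mathcal X\to\mathbb A^n_{\mathbb Z}$ be affine of finite type, let $f$ be a function on $\mathcal X$, and let $h\in\mathbb Z$. Put*
$$E_{\mathbb F}(c)=|\mathbb F|^{-h}\sum_{x\in\mathcal X_c(\mathbb F)}\psi(f(x)).$$
*There is a constant $C_0$ with the following property. Let $p>C_0$ and $s\ge2$, and suppose that the average of $|E_{\mathbb F}|^s$ over $\mathbb F^n$ is bounded as $\mathbb F/\mathbb F_p$ varies. Then $|E_{\mathbb F_p}|\le C_0$ outside a closed subset of $\mathbb A^n_{\mathbb F_p}$ of codimension at least $s/2$ and degree at most $C_0$.*

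*Proof.* We use the uniformity theorem of Katz and Laumon ([KL]; [FK, Theorem 2.1]). It provides a finite stratification of $\mathbb A^n$ over some $\mathbb Z[1/N]$ such that, for all large $p$, the sheaves $R^i\pi_!\mathscr L_{\psi(f)}$ are lisse on the strata modulo $p$ and have total rank $O(1)$. After refining, we may take the strata to be smooth. Their reductions have bounded degree.

Let $S$ be a connected component of a stratum modulo $p$. By Deligne [De2, 3.3.1, 3.4.1], on $S$ we have $E_{\mathbb F}=\sum n_\rho t_\rho$. Here the $\rho$ are distinct irreducible lisse sheaves, pure of integer weights. The $n_\rho$ are nonzero integers with $\sum|n_\rho|\operatorname{rank}\rho=O(1)$. If every weight is at most $0$, then $E_{\mathbb F_p}=O(1)$ on $S$, uniformly in $p$.

Otherwise the largest weight $w$ is at least $1$. Let $\rho$ and $\rho'$ have weight $w$. By the trace formula and Deligne's bound,
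$$p^{-m(\dim S+w)}\sum_{c\in S(\mathbb F_{p^m})}t_\rho(c)\overline{t_{\rho'}(c)}$$
equals, up to $o(1)$, the trace of the $m$th power of Frobenius on $H_c^{2\dim S}(S_{\overline{\mathbb F}_p},\rho\otimes\rho'^\vee)(\dim S)$. The eigenvalues there have modulus $1$. By Schur's lemma, the eigenvalue $1$ occurs once if $\rho=\rho'$ and not at all otherwise.

Taking Cesàro means in $m$, we obtain $\sum_{S(\mathbb F)}|E_{\mathbb F}|^2\ge\frac12|\mathbb F|^{\dim S+1}$ for infinitely many $\mathbb F$. For these, Hölder's inequality gives $\sum_{S(\mathbb F)}|E_{\mathbb F}|^s\gg|\mathbb F|^{\dim S+s/2}$. Hence $\dim S\le n-s/2$. The union of the closures of these $S$ is the required set. ∎

**Proposition 4.3.** *Let $s\ge2$ be even and $k=24s$. There is $C_1=C_1(s)$ such that, for every prime $p$ and each $R\in\{\mathbb Z/p,\mathbb Z/p^2\}$, there is a closed $\mathcal B\subset\mathbb A^{2k}_{\mathbb F_p}$ of codimension at least $s/2$ and degree at most $C_1$ with*
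$$|\tau_R(c)|\le C_1\quad\text{whenever }c\bmod p\notin\mathcal B.$$

*Proof.* Since $|\tau_R|\le|R|$, we may assume $p$ is large. For $R=\mathbb Z/p$, combine (4.2) with Lemmas 4.1 and 4.2.

For $c\in\mathbb F^{2k}$, let $N_{\mathbb F}(c)$ count the critical points of $\Psi_c$ in $(\mathbb F^\times)^{4k}$. Take $R=\mathbb Z/p^2$ in (4.2), and sum first over the lifts of each point modulo $p$. Only critical points survive, so
$$|\tau_{\mathbb Z/p^2}(c)|\le N_{\mathbb F_p}(c).$$
The same computation for $R=\mathbb F[t]/(t^2)$ gives
$$\tau_R(c+tc')=\sum_{\nabla\Psi_c=0}\psi\Big(\sum_i(a_i'n_i+b_i'm_i)\Big).$$
The mean square of this over $c'\in\mathbb F^{2k}$ is at least $N_{\mathbb F}(c)$. So the average of $N_{\mathbb F}^s$ is at most the average of $|\tau_R|^{2s}$, which is bounded by Lemma 4.1. Now apply Lemma 4.2 to the scheme of critical points, with $f=0$ and $h=0$. ∎

## 5. Proof of Theorem 4

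We may assume that $q$ is large. Fix an even $s\ge24/\varepsilon$ and put $k=24s$. On $\ell^2((\mathbb Z/q)^\times)$ define
$$\mathsf U_q(n,m)=\frac1{q\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}G(\chi)^2\bar\chi(n)\chi(m).$$
This matrix has norm at most $1$ and commutes with dilations. For $c\in\mathbb Z^{2k}$, define $T_q(c)$ in the same way as $\tau_R(c)$, using $\mathsf U_q$ and $D_a=\operatorname{diag}(e(an/q))$.

**Step 1: a pointwise bound.** By twisted multiplicativity of Gauss sums, $T_q(c)$ is a product of factors $T_{p^\nu}$ over $p^\nu\,\|\,q$. In each factor the $a_i$ and the $b_i$ are multiplied by units.

- Always $|T_{p^\nu}|\le p^\nu$.
- Imprimitive Gauss sums modulo $p^2$ vanish, so $T_{p^2}=\tau_{\mathbb Z/p^2}$.
- The matrix $\mathsf U_p$ differs from $U$ by the contribution of the principal character, which has norm $1/p$. So $T_p=\tau_{\mathbb Z/p}+O(k)$.

Proposition 4.3 therefore gives sets $\mathcal B_p$, of codimension at least $s/2$ and bounded degree, such that
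$$|T_q(c)|\le q_3\,q^{o(1)}\sum_{d\mid q/q_3}\mu^2(d)\,d^2\prod_{p\mid d}1_{\mathcal B_p}(c).\tag{5.1}$$

**Step 2: averaging over a small box.** Put $N=2q^{1-\varepsilon/2}$ and $H=\lfloor q/(6N)\rfloor$, so that $H\ge q^{\varepsilon/3}$. Let $c$ be uniformly distributed on the integer points of $[-2H,2H]^{2k}$.

A closed set of dimension $r$ and degree $D$ contains at most $D|A|^r$ points of any grid $A^{2k}$, by slicing and Bézout's theorem. Suppose that $d'$ is squarefree and is either prime or at most $H$. Then, by the Chinese remainder theorem,
$$\operatorname{Prob}\big(c\in\mathcal B_p\text{ for all }p\mid d'\big)\le q^{o(1)}\min(d',H)^{-s/2}.$$

Every squarefree $d\le q$ has such a divisor with $\min(d',H)\ge\min(d,H^{1/2})\ge d^{\varepsilon/6}$. To see this, take $d'=d$ if $d\le H$. Otherwise take a prime factor exceeding $H^{1/2}$ if there is one. Failing that, multiply prime factors until the product first exceeds $H^{1/2}$.

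Since $s\varepsilon/12\ge2$, each term of the sum in (5.1) has mean at most $q^{o(1)}$. So the mean of $|T_q(c)|$ is at most $q_3q^{o(1)}$.

**Step 3: the Schatten norm.** Let $\Pi$ be the projection onto the classes $n$ with $|n|\le N$, and let $\Delta=(2H+1)^{-1}\sum_{|a|\le H}D_a$. The matrix $\Delta$ is real and diagonal, and its entries are at least $1/2$ for $|n|\le N$. Hence
$$\|\Pi\mathsf U_q\Pi\|_{2k}^{2k}\ll\|\Delta\mathsf U_q\Delta\|_{2k}^{2k}=\operatorname{tr}\big(\Delta^2\mathsf U_q\Delta^2\mathsf U_q^*\big)^k.$$
Now $\Delta^2$ is a combination of the $D_a$ with $|a|\le2H$, with coefficients $O(1/H)$. Step 2 gives
$$\|\Pi\mathsf U_q\Pi\|_{2k}^{2k}\le q_3\,q^{o(1)}.\tag{5.2}$$

**Step 4: amplification.** Let $a$ and $b$ be unit vectors supported on integers coprime to $q$ with $|n|\le q^{1-\varepsilon}/q_3$. Put $J=q_3q^{\varepsilon/2}$. Let $\mathcal P$ be the set of primes in $(J,2J]$ not dividing $q$, so that $|\mathcal P|\gg J/\mathcal L$.

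For $l\in\mathcal P$, define the dilate $a^{(l)}$ by $a^{(l)}_{ln}=a_n$. It is supported on the multiples of $l$ in $[-N,N]$. Let $\mathbf A$ be the matrix with columns $a^{(l)}$, and define $\mathbf B$ from $b$ in the same way.

A nonzero integer in $[-N,N]$ has at most $2/\varepsilon$ prime factors in $\mathcal P$. By Cauchy's inequality, $\mathbf A$ and $\mathbf B$ have norm at most $(2/\varepsilon)^{1/2}$. Every diagonal entry of the $|\mathcal P|\times|\mathcal P|$ matrix $\mathbf A^*\Pi\mathsf U_q\Pi\mathbf B$ equals $\langle\mathsf U_qb,a\rangle$. Bounding its trace by Hölder's inequality gives
$$|\mathcal P|\,|\langle\mathsf U_qb,a\rangle|\le\frac2\varepsilon\,|\mathcal P|^{1-1/2k}\,\|\Pi\mathsf U_q\Pi\|_{2k}.$$
By (5.2), $|\langle\mathsf U_qb,a\rangle|\le q^{-\varepsilon/(4k)+o(1)}$. This proves Theorem 4. ∎

## 6. Proof of Theorem 3

**Corollary 6.1.** *If $B$ is a polynomial of length $q^{1-\varepsilon}/q_3$, then $\mathbb E\,L^2B=b_1+o(1)$.*

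*Proof.* Use (2.2) with $r=2$, $X=q_3q^{1+\varepsilon/2}$ and $Y=q^{1-\varepsilon/2}/q_3$. The first sum times $B$ has length $q^{2-\varepsilon/2+o(1)}$, so it contributes $b_1+o(1)$ by (2.1).

In the second sum, $W(\chi)^2=\pm G(\chi)^2/q$. Detect the parity by $(1\pm\chi(-1))/2$, and apply Theorem 4 with $\varepsilon/3$ in place of $\varepsilon$. Both coefficient sequences have $\ell^2$ norm $q^{o(1)}$, so this part is $o(1)$. ∎

To prove Theorem 3, pass to a subsequence along which $\eta\to\eta_0$. We may assume $\eta_0<1$. Fix $0<\theta<(1-\eta_0)/2$ and put $F=LM_\theta$. By (2.3), (2.5) and Corollary 6.1,
$$\mathbb EF\to1,\qquad\mathbb E|F|^2\to1+1/\theta,\qquad\mathbb EF^2\to1.$$
Thus (2.6) gives $\kappa_\pm(q)\ge2\theta/(1+2\theta)-o(1)$. Let $\theta\to(1-\eta_0)/2$. ∎

## 7. Proof of Theorem 1

The bound for $\kappa_-$ is contained in Theorem 3. In this section $q$ is prime, the characters are even, and $\frac12<\theta<\frac{51}{101}$.

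We use the theorem of Bui, Pratt, Robles and Zaharescu [BPRZ, Theorem 1.1], in polarised form. Let $A$ and $B$ have length $q^\theta$ and bounded coefficients. Suppose that $\Re\alpha,\Re\beta\ll1/\mathcal L$ and $\Im\alpha,\Im\beta\ll\mathcal L$. Then, for some $\delta_0>0$,
$$\begin{aligned}\mathbb E\,L(\tfrac12+\alpha,\chi)L(\tfrac12+\beta,\bar\chi)A\bar B={}&\zeta(1+\alpha+\beta)S_{\alpha,\beta}\\&+\Big(\frac q\pi\Big)^{-\alpha-\beta}\Gamma_{\alpha,\beta}\,\zeta(1-\alpha-\beta)S_{-\beta,-\alpha}+O(q^{-\delta_0}),\end{aligned}\tag{7.1}$$
where
$$S_{\alpha,\beta}=\sum_d\sum_{(m,n)=1}\frac{a_{dm}\bar b_{dn}}{d\,m^{1+\beta}n^{1+\alpha}},\qquad\Gamma_{\alpha,\beta}=\frac{\Gamma(\frac14-\frac\alpha2)\Gamma(\frac14-\frac\beta2)}{\Gamma(\frac14+\frac\alpha2)\Gamma(\frac14+\frac\beta2)}.$$
This is the only place where evenness is used. The authors state that their proof also covers odd characters, which would give the constant $9601/19196$ for $\kappa_-$ as well.

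Let $P$ be a smooth real function on $[0,\infty)$ that vanishes on $[\theta,\infty)$. Put $\lambda_m=\mu(m)P(\log m/\mathcal L)$ and
$$F_P(u)=L\Big(\frac12+\frac u{\mathcal L},\chi\Big)\sum_m\frac{\lambda_m\chi(m)}{m^{1/2+u/\mathcal L}},\qquad F_P=F_P(0).$$
Define a positive measure $\nu$ by
$$\int\phi\,d\nu=P(0)^2\phi(0)+\int_0^\theta\!\!\int_0^1P'(y)^2\phi(x+y)\,dx\,dy.$$

**Lemma 7.1.** *For fixed $u,v\in\mathbb C$,*
$$\mathbb E\,F_P(u)\overline{F_P(v)}\longrightarrow\int e^{-(u+\bar v)t}\,d\nu(t).$$
*Moreover, $\mathbb E|F_P(u)|^2\ll1$ uniformly for $\Re u=1$ and $|\Im u|\le\mathcal L^2$.*

*Proof.* Put $w=u+\bar v$, and suppose first that $w\ne0$. In (7.1) take $\alpha=u/\mathcal L$ and $\beta=\bar v/\mathcal L$, with $a_m=\lambda_mm^{-\alpha}$ and $\bar b_m=\lambda_mm^{-\beta}$. The two sums become $S(w,w)$ and $S(w,0)$, where
$$S(w,w')=\sum_d\sum_{(m,n)=1}\frac{\lambda_{dm}\lambda_{dn}}{d^{1+w/\mathcal L}(mn)^{1+w'/\mathcal L}}.$$

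Extend $P$ to a smooth compactly supported function on $\mathbb R$. Write $P(y)=\frac1{2\pi i}\int\widetilde P(z)e^{-zy}dz$ on the line $\Re z=|w|+1$, where $\widetilde P$ decays rapidly. Then $S(w,w')$ is the integral of $\widetilde P(z)\widetilde P(z')/(2\pi i)^2$ against
$$\prod_p\Big(1+p^{-1-(w+z+z')/\mathcal L}-p^{-1-(w'+z)/\mathcal L}-p^{-1-(w'+z')/\mathcal L}\Big).$$
This product is always $O(\mathcal L^3)$. For $|z|,|z'|\le\mathcal L^{1/2}$, comparison with $\zeta$ shows that it equals
$$(1+o(1))\frac{(w'+z)(w'+z')}{\mathcal L\,(w+z+z')}.$$
Writing $(w+z+z')^{-1}=\int_0^\infty e^{-(w+z+z')y}dy$, we obtain
$$\mathcal L\,S(w,w')\longrightarrow\int_0^\infty(w'P-P')^2e^{-wy}dy.$$

Integration by parts gives $\int(wP-P')^2e^{-wy}dy=wP(0)^2+\int P'^2e^{-wy}dy$. So the limit of (7.1) is
$$P(0)^2+\frac{1-e^{-w}}w\int_0^\infty P'(y)^2e^{-wy}dy=\int e^{-wt}d\nu(t).$$
For fixed $v$ the convergence is uniform on $|w|=1$, so Cauchy's formula gives the case $w=0$.

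In the last assertion, $w=2$ throughout. Only $\Gamma_{\alpha,\beta}$ depends on $\Im u$, and it is bounded by Stirling's formula. ∎

The next lemma uses Hölder's inequality as in [KMN], together with a count of Heath-Brown [HB].

**Lemma 7.2.** *Let $\theta\le\beta<\frac54(1-\theta)$. If $A$ and $B$ have lengths $q^\theta$ and $q^\beta$, then $\mathbb E\,LAB=a_1b_1+o(1)$.*

*Proof.* Use (2.2) with $r=1$ and $Y=q^{\theta+\beta-1+\varepsilon}$, where $\varepsilon>0$ is small. The first sum contributes $a_1b_1+o(1)$ by (2.1). Apply (2.4) to the second. The term $q_2=1$ contributes at most $q^{\theta+\beta-2+\varepsilon}$. It remains to bound the dyadic sums
$$T=\frac1{\sqrt{qHMN}}\sum_{h\sim H}\sum_{n\sim N}\Big|\sum_{m\sim M}a'_m\,e\Big(\pm\frac{h\overline{mn}}q\Big)\Big|,$$
where $H\le Yq^{o(1)}$, $M\le q^\theta$, $N\le q^\beta$ and $|a_m'|\le q^{o(1)}$.

Let $r(x)$ count the pairs $(h,n)$ with $h\bar n\equiv x$. Since $4HN<q$, the congruence $h_1n_2\equiv h_2n_1$ is an equality. Hence $\sum r(x)^{4/3}\le\sum r(x)^2\le HNq^{o(1)}$. Hölder's inequality gives
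$$T^4\le q^{o(1)}\frac{HN}{qM^2}\,\#\{m_i\sim M:\ \bar m_1+\bar m_2\equiv\bar m_3+\bar m_4 \pmod q\}.$$

Fix $m_3$ and $m_4$. Then $\bar m_3+\bar m_4\not\equiv0$. By the pigeonhole principle, it is congruent to $u\bar v$ with $0<|u|\ll(q/M)^{1/2}$ and $0<v\ll(qM)^{1/2}$. So $um_1m_2-v(m_1+m_2)=jq$ with $j\ll M^{3/2}q^{-1/2}$, and
$$(um_1-v)(um_2-v)=ujq+v^2\neq0.$$
The divisor bound leaves at most $q^{o(1)}(1+M^{3/2}q^{-1/2})$ choices of $(m_1,m_2)$. Therefore $T^4\le q^{(5\theta+4\beta-5)/2+\varepsilon+o(1)}$, which saves a power of $q$. ∎

Since $\theta>1/2$, Corollary 6.1 does not evaluate $\mathbb EF_P^2$. Cauchy's inequality bounds $|\mathbb EF_P^2-P(0)^2|$ by $\int P'^2+o(1)$, and with the choice of $P$ below this would give exactly $1/2$. We improve on it by first removing the initial part of the Dirichlet series of $F_P$.

**Lemma 7.3.** *If $\theta\le\beta<\frac54(1-\theta)$, then*
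$$\big|\mathbb EF_P^2-P(0)^2\big|\le\int_0^\theta P'(y)^2(1+y-\beta)\,dy+o(1).$$

*Proof.* Choose $\beta_1$ with $\beta<\beta_1<\frac54(1-\theta)$. Let $g:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[0,\beta]$, and compactly supported in $(-1,\beta_1)$. Put $\widetilde g(u)=\int g(t)e^{ut}dt$ and
$$Z=\frac1{2\pi i}\int_{\Re u=1}F_P(u)\,\widetilde g(u)\,e^{u^2/\mathcal L^2}du.$$
The range $|\Im u|>\mathcal L^2$ is negligible because of the Gaussian factor. Lemma 7.1 and dominated convergence give
$$\mathbb E|F_P-Z|^2\longrightarrow\int(1-g)^2d\nu\le\int_0^\theta P'(y)^2(1+y-\beta)\,dy.\tag{7.2}$$

Now move the contour to $\Re u=\mathcal L$ and expand the Dirichlet series. This gives
$$Z=\sum_n\frac{\chi(n)}{\sqrt n}\,g_q\Big(\frac{\log n}{\mathcal L}\Big)\sum_{m\mid n}\lambda_m,$$
where $g_q$ is the convolution of $g$ with $\frac{\mathcal L}{2\sqrt\pi}e^{-\mathcal L^2t^2/4}$. Up to $O(q^{-10})$, therefore, $Z$ is a polynomial of length $q^{\beta_1}$ with first coefficient $P(0)+o(1)$.

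It follows that $\mathbb EZ^2\to P(0)^2$ by (2.1), and that $\mathbb EF_PZ\to P(0)^2$ by Lemma 7.2. Combining these limits and (7.2) with
$$F_P^2=(F_P-Z)^2+2F_PZ-Z^2$$
proves the lemma. ∎

*Proof of Theorem 1.* Take $P=P_1+P_2$, where $P_1$ is supported in $[0,1-\theta)$ and $P_2$ is constant on $[0,1-\theta]$. Corollary 6.1 applies to $F_{P_1}^2$ and to $F_{P_1}F_{P_2}$. Their averages tend to $P_1(0)^2$ and $P_1(0)P_2(0)$. Using Lemma 7.3 for $P_2$ and Lemma 7.1 for $P$, we get
$$\mathbb E|F_P|^2+\Re\,\mathbb EF_P^2\le2P(0)^2+\int_0^{1-\theta}P'(y)^2dy+\int_{1-\theta}^\theta P'(y)^2(2+y-\beta)\,dy+o(1).$$
Also $\mathbb EF_P\to P(0)$ by (2.3).

Put $\rho=(\frac52-\beta)^{-1}$. Let $-P'$ approach, in $L^2$, the function equal to $1$ on $[0,1-\theta]$ and to $\rho$ on $[1-\theta,\theta]$. Then $P(0)$ and the sum of the two integrals both approach
$$\Theta=1-\theta+\rho(2\theta-1).$$
By (2.6), $\liminf\kappa_+(q)\ge2\Theta/(2\Theta+1)$.

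Finally let $\theta\to\frac{51}{101}$ and $\beta\to\frac{125}{202}$. Then
$$\rho\to\frac{101}{190},\qquad\Theta\to\frac{50}{101}+\frac1{190}=\frac{9601}{19190},\qquad\frac{2\Theta}{2\Theta+1}\to\frac{9601}{19196}.$$
The mean of this number and $\frac12$ is $0.500078\ldots$, which gives the bound for $\kappa(q)$. ∎

## 8. Proof of Theorem 2

Assume GRH, and suppose the theorem is false. Then, for some parity, the non-vanishing proportion is at most $\frac12+o(1)$ along a sequence $q\to\infty$. We work along this sequence.

Write the nontrivial zeros of $L(s,\chi)$ as $\frac12+i\gamma$. For fixed $f\in C_c^\infty(\mathbb R)$, put $\hat f(x)=\int f(t)e^{ixt}dt$ and $D(f)=\sum_\gamma\hat f(\gamma\mathcal L)$. The explicit formula [IK, §5.5] gives
$$D(f)=f(0)-\frac1{\mathcal L}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big(\chi(n)f\Big(\frac{\log n}{\mathcal L}\Big)+\bar\chi(n)f\Big(-\frac{\log n}{\mathcal L}\Big)\Big)+O\Big(\frac1{\mathcal L}\Big).\tag{8.1}$$

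We also have, uniformly in $x\in\mathbb R$,
$$\mathbb E\big(\#\{\gamma:|\gamma\mathcal L-x|\le1\}\big)^4\ll\log^4(2+|x|).\tag{8.2}$$
To see this, apply the explicit formula to $f_0(t)e^{-ixt}$, where $f_0$ is supported in $[-\frac14,\frac14]$ and $\hat f_0\ge1_{[-1,1]}$. The conductor and gamma factor contribute $O(\log(2+|x|))$. By (2.1), the prime sums have fourth moment
$$\ll1+\mathcal L^{-4}\sum_{n\le\sqrt q}\frac{(\Lambda*\Lambda)(n)^2}{n}\ll1.$$

**Step 1: the low zeros lie near a lattice.** Let $g$ be smooth, real, even and supported in $(-1,1)$. Taking $f=g*g$ in (8.1) and using (2.1), we get
$$\mathbb E\sum_\gamma\hat g(\gamma\mathcal L)^2=\int g^2+o(1).$$
By assumption, the central zeros contribute at least $(\frac12-o(1))(\int g)^2$ to the left side.

Let $g$ approach $1_{[-1,1]}$ in $L^2$. Then $\int g^2-\frac12(\int g)^2\to0$, and $\hat g(x)\to2(\sin x)/x$ uniformly. Hence, for every compact set $K$ disjoint from $\pi\mathbb Z$,
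$$\mathbb E\,\#\{\gamma:\gamma\mathcal L\in K\}\longrightarrow0.\tag{8.3}$$

**Step 2: two prime sums must agree.** Fix a smooth $h\ge0$ supported in $(1.02,1.03)$, with $\int h=1$. Put $f(t)=h(t)-h(t+2)$. Then $\hat f(x)=\hat h(x)(1-e^{-2ix})$ is a Schwartz function that vanishes on $\pi\mathbb Z$.

By (8.2), the zeros with $\gamma\mathcal L$ large, or close to $\pi\mathbb Z$, contribute arbitrarily little to $\mathbb E|D(f)|$. By (8.3), the rest contribute $o(1)$. So $\mathbb E|D(f)|\to0$. Also $\mathbb E|D(f)|^4\ll1$ by (8.2), and Hölder's inequality gives $\mathbb E|D(f)|^2\to0$.

By (8.1), this means that $\mathbb E|A-\bar B|^2\to0$, where
$$A=\frac1{\mathcal L}\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}h\Big(\frac{\log n}{\mathcal L}\Big),\qquad B=\frac1{\mathcal L}\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}h\Big(2-\frac{\log n}{\mathcal L}\Big).$$
Let $F=LM_\theta$ with $\theta=0.01$. By (2.5) and Cauchy's inequality,
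$$\mathbb E\,FA-\mathbb E\,F\bar B\longrightarrow0.\tag{8.4}$$

**Step 3: $\mathbb E\,F\bar B\to1$.** By (2.2) with $X=q^{1.005}$, the function $F$ is, up to a negligible error, a polynomial of length $q^{1.015+o(1)}$. Its coefficient at each prime in $[q^{0.97},q^{0.98}]$ is $1+o(1)$. The polynomial $B$ is supported in that range. So (2.1) applies, and it gives
$$\mathbb E\,F\bar B=\frac1{\mathcal L}\sum_p\frac{\log p}p\,h\Big(2-\frac{\log p}{\mathcal L}\Big)+o(1)=1+o(1).$$

**Step 4: $\mathbb E\,FA\to0$.** Use (2.2) with $X=q^{0.95}$ and $Y=q^{0.05}$. The first sum times $M_\theta A$ has length $q^{1.99+o(1)}$ and first coefficient $0$. It contributes $o(1)$ by (2.1).

In the second sum, apply (2.4). Estimate trivially the sums over the mollifier and the dual variable, which costs $q^{0.03+o(1)}$. The result is at most
$$q^{-1.47+o(1)}\sum_{r\mid q}r\max_{(a,r)=1}\Big|\sum_{(n,q)=1}\frac{\Lambda(n)}{\sqrt n}\,h\Big(\frac{\log n}{\mathcal L}\Big)e\Big(\frac{a\bar n}r\Big)\Big|.$$
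The inner sum is trivially $O(q^{0.515})$. So the divisors $r\le q^{0.9}$ contribute at most $q^{-0.055+o(1)}$.

For the other divisors we use the theorem of Fouvry and Shparlinski [FS, Theorem 3.1]. For any modulus $r$, any $a$ coprime to $r$, and $r^{3/4}\le x\le r^{4/3}$, it states that
$$\sum_{p\sim x,\ p\nmid r}e(a\bar p/r)\ll\big(x^{15/16}+r^{1/4}x^{2/3}\big)r^{o(1)}.$$
If $q^{0.9}<r\le q\le x\le q^{1.03}$, dyadic summation bounds the corresponding sum over $p\le x$ by $x^{15/16+o(1)}$. By partial summation, our inner sum is at most $q^{1.03\cdot7/16+o(1)}\le q^{0.451}$. These divisors contribute at most $q^{-0.019+o(1)}$.

Steps 3 and 4 contradict (8.4). This proves Theorem 2. ∎
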